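\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbf{P}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\MA}{\mathrm{MA}}
\newcommand{\cf}{\operatorname{cf}}
\newenvironment{statement}[1]
 {\par\medskip\noindent\textbf{#1.}\ \itshape}{\par\medskip}
\newenvironment{plainitem}[1]
 {\par\medskip\noindent\textbf{#1.}\ }{\par\medskip}

\title[Martin's axiom and the Erd\H{o}s--Dushnik--Miller theorem]
{Martin's Axiom, Indestructible Colorings and the Extent of the
Erd\H{o}s--Dushnik--Miller Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that Martin's axiom with the negation of CH does not imply that
$\omega_1\to(\omega_1,\alpha)^2$ for all countable $\alpha$. More exactly, it
implies this relation if and only if $\alpha\le\omega^2$. The counterexample is
a coloring with no green set of order type $\omega^2+1$ to which no ccc forcing
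can add an uncountable red set. The same threshold can occur at
$\aleph_{\omega_1}$, whether or not this cardinal is a strong limit.
\end{abstract}

\maketitle

\section*{\S 0. INTRODUCTION}

The Erd\H{o}s--Dushnik--Miller theorem gives $\kappa\to(\kappa,\omega+1)^2$
whenever $\kappa$ is regular and uncountable; see \cite{EHMR}, Theorem 11.3. One
can try to extend it by letting $\kappa$ be singular, or by lengthening
$\omega+1$. Shelah and Stanley \cite{SS} took up the first problem, and Shelah
\cite{Sh} went on to prove $\lambda\to(\lambda,\omega+1)^2$ whenever
$\omega<\cf\lambda$ and $2^{\cf\lambda}<\lambda$. In the models of Theorem 4* of
\cite{SS}, every relation $\kappa\to(\kappa,\alpha)^2$ with
$\alpha<\kappa=\cf\lambda$ lifts to $\lambda$. For the principal example,
$\lambda=\aleph_{\omega_1}$, this leaves us with the second problem at
$\omega_1$, where the most one can hope for is
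\begin{equation}
\omega_1\to(\omega_1,\alpha)^2\quad\text{for all }\alpha<\omega_1.
\end{equation}

Hajnal \cite{Ha} showed that under CH, (1) fails already for $\alpha=\omega+2$.
The same failure follows from $\mathfrak b=\aleph_1$ \cite{To2}, and from the
existence of a Suslin tree \cite{RT}. Erd\H{o}s and Hajnal \cite{EH} asked
whether it is provable in ZFC. The first progress was due to Laver \cite{La}, who
derived a bipartite version of the positive relation from $\MA_{\aleph_1}$.
Todor\v{c}evi\'c \cite{To1} then proved that (1) is consistent with
$\MA_{\aleph_1}$ and follows from the Proper Forcing Axiom. To our knowledge, it
has remained open since then whether Martin's axiom is enough, that is, whether
\begin{equation}
\MA_{\aleph_1}\ \Longrightarrow\ \omega_1\to(\omega_1,\alpha)^2
\quad\text{for all }\alpha<\omega_1.
\end{equation}

We show that (2) is not provable, and we find the least $\alpha$ for which it is
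not. As in \cite{SS}, the first color is red and the second is green. Our main
result is the following.

\begin{statement}{Theorem 1}
Suppose that $2^{\aleph_1}=\aleph_2$. There is a ccc partial ordering $\PP$ of
power $\aleph_2$ which adds a coloring
$c:[\omega_1]^2\to\{\text{red},\text{green}\}$ such that the following hold in
every ccc extension of $V^{\PP}$:
\begin{enumerate}
\item[(a)] there is no green set of order type $\omega^2+1$;
\item[(b)] for all uncountable $X,Y\subseteq\omega_1$ there is a green pair
$x<y$ with $x\in X$ and $y\in Y$. In particular, there is no uncountable red set.
\end{enumerate}
\end{statement}

The combinatorial preparation is carried out in \S1, and the theorem is proved in
\S2. Since Martin's axiom can be forced by a ccc partial ordering, we obtain:

\begin{statement}{Corollary 2}
Suppose that $2^{\aleph_1}=\aleph_2\le\theta=\theta^{<\theta}$. Then some ccc
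extension satisfies $\MA$, $2^{\aleph_0}=\theta$ and
$\omega_1\not\to(\omega_1,\omega^2+1)^2$.
\end{statement}

The ordinal $\omega^2+1$ cannot be lowered, because of the next theorem. We do not
claim this theorem as new; we recall it as a result of Todor\v{c}evi\'c. A proof
is included in \S3.

\begin{statement}{Theorem 3}
$\MA_{\aleph_1}$ implies $\omega_1\to(\omega_1,\omega^2)^2$.
\end{statement}

Thus, if ZFC is consistent, $\omega^2$ is the largest second goal that
$\MA_{\aleph_1}$ guarantees. It also follows that
$\omega_1\to(\omega_1,\omega+2)^2$ does not imply (1). In \S4 we return to
singular cardinals, and find the same threshold there.

\begin{statement}{Theorem 4}
Suppose that GCH holds in $V$, and let $W$ be the model of Corollary 2 for
$\theta=\aleph_2$. Let $\lambda$ be a singular cardinal of cofinality $\omega_1$.
Then, in $W$,
\[
\lambda\to(\lambda,\alpha)^2\quad\text{iff}\quad\alpha\le\omega^2.
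\]
This equivalence and $\MA$ both remain true after adding $\lambda$ Cohen subsets
of $\aleph_3$ to $W$, when $\lambda$ is no longer a strong limit.
\end{statement}

\noindent\textbf{Remarks.}
\begin{enumerate}
\item To make $c$ indestructible we add many uncountable families of triples,
with a green pair between any two triples of the same family. A forcing which adds
an uncountable red set will acquire an uncountable antichain from one of these
families. The difficulty is to supply all these green pairs without creating long
green sets. We let each triple use either of its first two points, and Lemma 1.4
shows that the choices can be made so that no point serves two families at once.
This makes it possible to mark the green pairs with labels in such a way that a
green set of type $\omega^2+1$ would yield an infinite decreasing sequence of
ordinals.

\item Protecting an object by adding antichains to the forcings that threaten it,
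with points separated by clubs, goes back to Avraham and Shelah \cite{AS}.
Szentmikl\'ossy \cite{Sz} showed that S-spaces can exist under $\MA_{\aleph_1}$.
Our overall plan, which is to make the example ccc-indestructible in $\omega_2$
steps using ever thinner clubs and only then to force $\MA$, is the one used for
S- and L-spaces by Abraham and Todor\v{c}evi\'c \cite{AT} and developed by Soukup
\cite{So}. What we add is a way of doing this while keeping a countable bound on
the order types of green sets.

\item A set is red (green) if all of its pairs are. For sets of ordinals, $a<b$
means that every member of $a$ is below every member of $b$. If $f$ is defined on
pairs, we write $f(x,y)$ for $f(\{x,y\})$, always with $x<y$. Clubs are club
subsets of $\omega_1$. For the standard facts on forcing and Martin's axiom, see
\cite{Ku}.
\end{enumerate}

\section*{\S 1. CHOOSING THE TRIPLES}

Throughout this section we work in $V$ and assume that $2^{\aleph_1}=\aleph_2$.

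\begin{plainitem}{(1.1) Definition}
A \emph{triple} is a set $t=\{t_0,t_1,t_2\}$ with $t_0<t_1<t_2<\omega_1$. We call
$t_0,t_1$ its \emph{feet} and $t_2$ its \emph{head}. A club $C$ divides $\omega_1$
into \emph{$C$-intervals}: $x<y$ lie in the same one iff $C\cap(x,y]=\emptyset$. A
set $A$ of triples is \emph{wide} if for every club $C$ and every $\gamma<\omega_1$
there is $t\in A$ such that $t_0>\gamma$ and the points of $t$ lie in three
different $C$-intervals.
\end{plainitem}

Fix a list $(A_\nu\mid\nu<\omega_2)$ of the wide sets in which each of them occurs
$\aleph_2$ times.

\begin{statement}{(1.2) Lemma}
There are clubs $C_\nu$, uncountable sets $T_\nu\subseteq A_\nu$ and functions
$n_\nu:T_\nu\to\omega$, for $\nu<\omega_2$, and ordinals
$\gamma(\mu,\nu)<\omega_1$, for $\mu<\nu<\omega_2$, such that:
\begin{enumerate}
\item $T_\nu$ is linearly ordered by $<$, and no $C_\nu$-interval contains two
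points of $\bigcup T_\nu$;
\item if $\mu<\nu$, $s\in T_\mu$ and $s_2>\gamma(\mu,\nu)$, then $s$ is included in
a single $C_\nu$-interval;
\item if $\mu<\nu$, $s\in T_\mu$, $t\in T_\nu$ and $s_2=t_2>\gamma(\mu,\nu)$, then
$n_\mu(s)<n_\nu(t)$ and $s_1>t_1$.
\end{enumerate}
\end{statement}

\begin{proof}
We proceed by recursion on $\nu$. For each $\mu<\nu$ the triples in $T_\mu$ are
pairwise disjoint, so
\[
C^*_\mu=\{\delta<\omega_1\mid\text{for all }s\in T_\mu,\
s_0<\delta\text{ implies }s_2<\delta\}
\]
is a club. Since $|\nu|\le\aleph_1$, a diagonal intersection gives a club $C_\nu$
such that $C_\nu\setminus C^*_\mu$ is countable for all $\mu<\nu$. If $s\in T_\mu$
is not included in a single $C_\nu$-interval, then $(s_0,s_2]$ meets
$C_\nu\setminus C^*_\mu$. For fixed $\mu$ there are only countably many such $s$;
call them \emph{exceptional}.

Write $\nu$ as the union of a nondecreasing sequence $(a_\xi\mid\xi<\omega_1)$ of
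countable sets. As $A_\nu$ is wide, we can choose $t^\xi\in A_\nu$, by recursion on
$\xi<\omega_1$, with the following properties. The points of $t^\xi$ lie in three
different $C_\nu$-intervals, these intervals lie above all the triples chosen
earlier, and $t^\xi_0>\gamma(\mu,\mu')$ for all $\mu<\mu'$ in $a_\xi$. Let
$T_\nu=\{t^\xi\mid\xi<\omega_1\}$. Then (1) holds.

Let $u_\xi$ be the set of $\mu\in a_\xi$ for which $T_\mu$ contains a triple with
head $t^\xi_2$. This triple is unique; denote it by $s^\mu$. By the instances of
(3) already established, $\mu\mapsto s^\mu_1$ is a strictly decreasing function on
$u_\xi$. Hence $u_\xi$ is finite, and we can choose $n_\nu(t^\xi)<\omega$ greater
than $n_\mu(s^\mu)$ for all $\mu\in u_\xi$.

Finally, for $\mu<\nu$, choose $\gamma(\mu,\nu)$ above all exceptional members of
$T_\mu$ and above the countably many $t^\xi$ with $\mu\notin a_\xi$. This gives (2)
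and the first inequality in (3). For the second inequality, note that by (2), $s_1$
lies in the $C_\nu$-interval of $s_2=t_2$, whereas by (1), $t_1$ lies in an earlier
one.
\end{proof}

We fix these objects from now on. By (1.2)(1), a member of $T_\nu$ is determined by
any one of its points, and a foot of a member of $T_\nu$ is never the head of a
member of $T_\nu$.

\begin{plainitem}{(1.3) Definition}
For $z<\omega_1$, a \emph{label for $z$} is a member of $\omega\times z$. Labels
$(m,a)$ and $(n,b)$ are \emph{opposed} if either $m<n$ and $a>b$, or $n<m$ and
$b>a$. For $t\in T_\nu$ we put
\[
\ell_\nu(t)=(n_\nu(t),t_1),
\]
which is a label for $t_2$. For finite $S\subseteq\omega_2$, we let
$\gamma(S)=\sup\{\gamma(\mu,\nu)\mid\mu<\nu\text{ in }S\}$.
\end{plainitem}

Each $z$ has only countably many labels. Moreover,
\[
(*)\qquad\text{there is no infinite sequence of pairwise opposed labels.}
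\]
Indeed, their first coordinates would be distinct, and if we listed the labels with
the first coordinates increasing, the second coordinates would decrease.

\begin{statement}{(1.4) Lemma}
Let $S\subseteq\omega_2$ be finite, and let $J$ be a finite set of pairs $(\nu,t)$
with $\nu\in S$, $t\in T_\nu$ and $t_2>\gamma(S)$.
\begin{enumerate}
\item If $(\mu,s),(\nu,t)\in J$, $\mu\ne\nu$ and $s_2=t_2$, then $\ell_\mu(s)$ and
$\ell_\nu(t)$ are opposed.
\item There is a one-to-one function $\varphi$ on $J$ such that $\varphi(\nu,t)$ is
always a foot of $t$.
\end{enumerate}
\end{statement}

\begin{proof}
Part (1) is (1.2)(3). For (2), regard each $(\nu,t)\in J$ as an edge joining $t_0$
to $t_1$. We claim that the resulting multigraph has no cycle, not even one of
length two. Given a cycle, choose an edge $(\nu,t)$ on it with $\nu$ as large as
possible, and let $I$ be the $C_\nu$-interval containing $t_0$. By (1.2)(1), the
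edge $(\nu,t)$ has exactly one end in $I$, and the other edges with index $\nu$
have none. By (1.2)(2), an edge with smaller index has both ends in $I$ or neither.
So the cycle has exactly one edge between $I$ and its complement, which is
impossible.

The multigraph is therefore a finite forest. Choose a root in each component, and
let $\varphi$ assign to each edge its end farther from the root.
\end{proof}

\section*{\S 2. ADDING AN INDESTRUCTIBLE COLORING}

We are now ready for the main theorem.

\begin{statement}{Theorem 1}
Suppose that $2^{\aleph_1}=\aleph_2$. There is a ccc partial ordering $\PP$ of
power $\aleph_2$ which adds a coloring
$c:[\omega_1]^2\to\{\text{red},\text{green}\}$ such that the following hold in
every ccc extension of $V^{\PP}$:
\begin{enumerate}
\item[(a)] there is no green set of order type $\omega^2+1$;
\item[(b)] for all uncountable $X,Y\subseteq\omega_1$ there is a green pair
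$x<y$ with $x\in X$ and $y\in Y$.
\end{enumerate}
\end{statement}

The proof occupies (2.1)--(2.5). We first describe the structure which guarantees
(a).

\begin{plainitem}{(2.1) Definition}
A \emph{marked graph} is a system $(E,e,\ell,B)$, where $E\subseteq[\omega_1]^2$
and $e,\ell,B$ are functions on $E$, such that:
\begin{enumerate}
\item if $y<z$ and $\{y,z\}\in E$, then $e(y,z)<\omega$, $\ell(y,z)$ is a label for
$z$, and $B(y,z)$ is a finite set of labels for $z$, each opposed to $\ell(y,z)$;
\item if $x<y<z$ and $\{x,z\},\{y,z\}\in E$, then $e(x,z)\ne e(y,z)$;
\item if $x<y<z$ form a triangle in $E$, then
\[
e(x,z)<e(y,z)\quad\text{or}\quad\ell(x,z)\in B(y,z).
\]
\end{enumerate}
\end{plainitem}

\begin{statement}{(2.2) Lemma}
A marked graph has no complete subgraph of order type $\omega^2+1$.
\end{statement}

\begin{proof}
Suppose that $\bigcup_{n<\omega}K_n\cup\{z\}$ is complete, where
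$K_0<K_1<\dots<\{z\}$ and each $K_n$ has type $\omega$. Let $m<n$ and $y\in K_n$.
By (2.1)(2), only finitely many $x\in K_m$ satisfy $e(x,z)<e(y,z)$. So, by
(2.1)(3),
\[
(**)\qquad \ell(x,z)\in B(y,z)\quad\text{for all but finitely many }x\in K_m.
\]
As $B(y,z)$ is finite, for each $m$ there is a label $l_m$ such that
$\ell(x,z)=l_m$ for infinitely many $x\in K_m$. Given $m<n$, apply $(**)$ to some
$y\in K_n$ with $\ell(y,z)=l_n$. We get $l_m\in B(y,z)$, so $l_m$ is opposed to
$l_n$. This contradicts $(*)$.
\end{proof}

\begin{plainitem}{(2.3) Definition}
A condition in $\PP$ is a system $p=(E,e,\ell,B,F)$ in which $(E,e,\ell,B)$ is a
finite marked graph, $F$ is a finite set of pairs $(\nu,t)$ with $\nu<\omega_2$ and
$t\in T_\nu$, and whenever $(\nu,s),(\nu,t)\in F$ and $s<t$:
\begin{enumerate}
\item $\{s_0,t_2\}\in E$ or $\{s_1,t_2\}\in E$;
\item if $\{s_2,t_2\}\in E$, then $\ell_\nu(t)\in B(s_2,t_2)$.
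\end{enumerate}
A condition $q$ extends $p$ if each coordinate of $q$ includes the corresponding
coordinate of $p$. We write $v(p)$ for the set of points occurring in the edges or
triples of $p$, and $i(p)$ for the set of indices $\nu$ occurring in $F^p$.
\end{plainitem}

Clearly $\PP$ has power $\aleph_2$. If $G\subseteq\PP$ is generic, let $c$ color a
pair green iff it belongs to $E^p$ for some $p\in G$. Since $G$ is directed, the
union of the marked graphs in $G$ is a marked graph. It remains one in every
further ccc extension, so Lemma 2.2 gives (a).

\begin{statement}{(2.4) Lemma}
Every uncountable subset of $\PP$ has an uncountable subset whose members are
pairwise compatible. In particular, $\PP$ is ccc.
\end{statement}

\begin{proof}
From the given set we can extract $(p_\xi\mid\xi<\omega_1)$ so that, for some
finite sets $R\subseteq\omega_1$ and $S\subseteq\omega_2$ and all
$\xi<\eta<\omega_1$:
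\begin{enumerate}
\item[(i)] $v(p_\xi)=R\cup D_\xi$, where $R<D_\xi<D_\eta$;
\item[(ii)] $i(p_\xi)\cap i(p_\eta)=S$;
\item[(iii)] $p_\xi$ and $p_\eta$ induce the same marked graph on $R$;
\item[(iv)] $D_\xi$ lies above $\gamma(S)$, and above every member of
$\bigcup_{\nu\in S}T_\nu$ which meets $R$;
\item[(v)] the set $\{(\nu,t)\in F^{p_\xi}\mid\nu\in S,\ t\subseteq R\}$ does not
depend on $\xi$.
\end{enumerate}
Here (i) and (ii) come from the $\Delta$-system lemma. For (iii), there are only
countably many marked graphs on $R$. For (iv) and (v), only finitely many members
of $\bigcup_{\nu\in S}T_\nu$ meet $R$.

By (iv), if $(\nu,t)\in F^{p_\xi}$ and $\nu\in S$, then $t\subseteq R$ or
$t\subseteq D_\xi$. Put
\[
J_\xi=\{(\nu,t)\in F^{p_\xi}\mid\nu\in S,\ t\subseteq D_\xi\}.
\]
Lemma 1.4 applies to each $J_\xi$.

Fix $\xi<\eta$, and write $p=p_\xi$, $q=p_\eta$. We construct a common extension
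$(E,e,\ell,B,F)$. Let $F=F^p\cup F^q$, and let $\varphi:J_\xi\to D_\xi$ be given by
(1.4)(2). We keep the edges of $p$ and $q$ with their marks, and we add the
\emph{new edges}
\[
\{\varphi(\nu,s),\,t_2\},\qquad\text{for }(\nu,s)\in J_\xi\text{ and }
(\nu,t)\in J_\eta.
\]
Consider a new edge $\{x,z\}$, with $x=\varphi(\nu,s)$ and $z=t_2$. As $\varphi$ is
one-to-one, $x$ determines $\nu$, and then $z$ determines $t$. Fixing $N<\omega$
above all values of $e^p$ and $e^q$, we may therefore define
\begin{align*}
e(x,z)&=N+|D_\xi\cap x|,\\
\ell(x,z)&=\ell_\nu(t),\\
B(x,z)&=\{\ell_\mu(u)\mid(\mu,u)\in J_\eta,\ u_2=z,\ \mu\ne\nu\}.
\end{align*}

By (iii), the resulting structure induces the marked graph of $p$ on $v(p)$, and
that of $q$ on $v(q)$. Its edges between $D_\xi$ and $D_\eta$ are exactly the new
edges. Clause (2.1)(1) holds for the new edges by (1.4)(1). Clause (2.1)(2) holds
because the new edges with a given upper end receive distinct numbers, all at least
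$N$.

For (2.1)(3), let $x<y<z$ be a triangle included in neither $v(p)$ nor $v(q)$. It
meets both $D_\xi$ and $D_\eta$. So $z\in D_\eta$ and $y\notin R$, and there are
two cases.

\smallskip
\emph{Case 1: $y\in D_\xi$.} The edge $\{y,z\}$ is new. If $x\in R$, then
$e(x,z)<N\le e(y,z)$. If $x\in D_\xi$, then $\{x,z\}$ is also new, and
$e(x,z)<e(y,z)$ by definition.

\smallskip
\emph{Case 2: $y\in D_\eta$.} Now $x\in D_\xi$, and both $\{x,y\}$ and $\{x,z\}$
are new. Since $\varphi$ is one-to-one, these two edges were added for the same
index $\nu$. Thus there are $(\nu,u),(\nu,t)\in J_\eta$ with $u_2=y$ and $t_2=z$.
We have $u<t$, and $\{y,z\}$ is an edge of $q$. By (2.3)(2) for $q$,
\[
\ell(x,z)=\ell_\nu(t)\in B(y,z).
\]

So we have a marked graph. It remains to check (2.3) for $(\mu,s),(\mu,u)\in F$
with $s<u$. There is nothing to do if both belong to $F^p$ or both belong to $F^q$.
Otherwise $\mu\in S$ by (ii), and by (v), $(\mu,s)\in J_\xi$ and
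$(\mu,u)\in J_\eta$. The new edge $\{\varphi(\mu,s),u_2\}$ gives (2.3)(1). For
(2.3)(2), suppose that $\{s_2,u_2\}\in E$. This edge is new; let $\nu$ be the index
for which it was added. Then $s_2$ is a foot of a member of $T_\nu$ and the head of
a member of $T_\mu$, so $\mu\ne\nu$. Hence $\ell_\mu(u)\in B(s_2,u_2)$, by the
definition of $B$.
\end{proof}

\begin{statement}{(2.5) Lemma}
If $\dot\QQ$ is a $\PP$-name for a ccc partial ordering, then $\PP*\dot\QQ$ forces
\textup{(b)}.
\end{statement}

\begin{proof}
By Lemma 2.4, $\PP*\dot\QQ$ is ccc. Suppose that some $r\in\PP*\dot\QQ$ forces that
$\dot X$ and $\dot Y$ are uncountable subsets of $\omega_1$, and that every pair
$x<y$ with $x\in\dot X$ and $y\in\dot Y$ is red. In $V$, let $A$ be the set of
triples $t$ such that some extension of $r$ forces
\[
t_0,t_1\in\dot X\quad\text{and}\quad t_2\in\dot Y.
\]
Since $r$ forces $\dot X$ and $\dot Y$ to be unbounded in $\omega_1$, the set $A$
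is wide. For each $t\in A$, choose such an extension $(p_t,\dot q_t)$.

At most $\aleph_1$ indices occur in the $p_t$, and $A$ appears $\aleph_2$ times in
our list. So there is $\nu$ such that $A_\nu=A$ and $\nu\notin i(p_t)$ for all
$t\in A$. For $t\in T_\nu$, let $p'_t$ result from $p_t$ by adding $(\nu,t)$ to its
last coordinate. This is a condition, because it has only one triple with index
$\nu$.

By the ccc, there are $s<t$ in $T_\nu$ such that $(p'_s,\dot q_s)$ and
$(p'_t,\dot q_t)$ have a common extension $(p,\dot q)$. By (2.3)(1),
$\{s_j,t_2\}\in E^p$ for some $j<2$. Then $(p,\dot q)$ extends $r$ and forces that
$s_j\in\dot X$, $t_2\in\dot Y$ and $\{s_j,t_2\}$ is green, a contradiction.
\end{proof}

Theorem 1 is now proved. For Corollary 2, note that $\theta^{<\theta}=\theta$ still
holds in $V^{\PP}$, since $\PP$ is ccc and has power at most $\theta$. Over
$V^{\PP}$, force with the usual ccc partial ordering of power $\theta$ for
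$\MA+2^{\aleph_0}=\theta$. By Theorem 1, $c$ witnesses
$\omega_1\not\to(\omega_1,\omega^2+1)^2$ in the resulting model.

\section*{\S 3. USING MARTIN'S AXIOM}

Next we verify that no ordinal below $\omega^2+1$ would do in Corollary 2.

\begin{statement}{Theorem 3}
$\MA_{\aleph_1}$ implies $\omega_1\to(\omega_1,\omega^2)^2$.
\end{statement}

Assume $\MA_{\aleph_1}$, and let $c$ be a coloring of $[\omega_1]^2$ with no
uncountable red set.

\begin{statement}{(3.1) Lemma}
Every uncountable $X\subseteq\omega_1$ includes a green set $K$ of type $\omega$
and an uncountable set $X'>K$ such that all pairs between $K$ and $X'$ are green.
\end{statement}

\begin{proof}
Order the finite red subsets of $X$ by inclusion. If this ordering were ccc, then
by $\MA_{\aleph_1}$ uncountably many singletons would be pairwise compatible, and
their union would be red. So there is an uncountable antichain. Passing to a
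$\Delta$-system and deleting its root, we obtain $k<\omega$ and sets
$a_\xi=\{x^\xi_i\mid i<k\}\subseteq X$, for $\xi<\omega_1$, such that whenever
$\xi<\eta$, we have $a_\xi<a_\eta$ and some pair between $a_\xi$ and $a_\eta$ is
green.

Let $M\prec H(\aleph_2)$ be countable and contain $c$ and
$(x^\xi_i\mid\xi<\omega_1,\ i<k)$. Let $\delta=M\cap\omega_1$, and let $\mathcal Z$
be the family of uncountable subsets of $\omega_1$ which belong to $M$. Call
$H\subseteq\delta$ \emph{dense} if it meets every member of $\mathcal Z$. Then
$\delta$ is dense, and a dense set stays dense when finitely many points are
removed. Let $\mathcal F$ be maximal among the filters on $\delta$ consisting of
dense sets.

For $\delta\le\eta<\omega_1$, the finitely many sets
\[
Y^\eta_{ij}=\{\xi<\delta\mid\{x^\xi_i,x^\eta_j\}\text{ is green}\}\qquad(i,j<k)
\]
cover $\delta$. So $\delta\setminus Y^\eta_{ij}\notin\mathcal F$ for some $i,j$. By
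maximality there is $H_\eta\in\mathcal F$ such that $H_\eta\setminus Y^\eta_{ij}$
is not dense. That is, $H_\eta\cap Z\subseteq Y^\eta_{ij}$ for some
$Z\in\mathcal Z$. As $\mathcal Z$ is countable, the same $i,j,Z$ work for all
$\eta$ in an uncountable set $U$.

Apply $\MA_{\aleph_1}$ to the usual $\sigma$-centered ordering for diagonalizing
$\mathcal F$. Since every member of $\mathcal F$ meets every member of
$\mathcal Z$, we obtain a dense set $H$ such that $H\setminus H_\eta$ is finite for
all $\eta\in U$. By shrinking $U$ and removing a finite set from $H$, we may assume
that $H\subseteq H_\eta$ for all $\eta\in U$.

Put $Z_0=Z$. Given $Z_n\in\mathcal Z$, for $\xi\in Z_n$ let
\[
Z_n(\xi)=\{\zeta\in Z_n\mid\zeta>\xi\text{ and }\{x^\xi_i,x^\zeta_i\}
\text{ is green}\}.
\]
If $Z_n(\xi)$ were countable for uncountably many $\xi\in Z_n$, a recursion of
length $\omega_1$ would produce an uncountable red set. So the $\xi\in Z_n$ for
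which $Z_n(\xi)$ is uncountable form a member of $\mathcal Z$. Choose one of them,
$\xi_n$, in $H$, and put $Z_{n+1}=Z_n(\xi_n)\in\mathcal Z$. All $\xi_n$ belong to
$H\cap Z$, so $K=\{x^{\xi_n}_i\mid n<\omega\}$ and $X'=\{x^\eta_j\mid\eta\in U\}$
are as required.
\end{proof}

Starting with $X_0=\omega_1$, apply the lemma to $X_n$ to obtain $K_n$ and
$X_{n+1}$. Then $\bigcup_{n<\omega}K_n$ is green and has order type $\omega^2$.
This proves Theorem 3.

\section*{\S 4. LIFTING TO SINGULAR CARDINALS}

It remains to transfer the threshold to singular cardinals of cofinality
$\omega_1$.

\begin{statement}{Theorem 4}
Suppose that GCH holds in $V$, and let $W$ be the model of Corollary 2 for
$\theta=\aleph_2$. Let $\lambda$ be a singular cardinal of cofinality $\omega_1$.
Then, in $W$, $\lambda\to(\lambda,\alpha)^2$ iff $\alpha\le\omega^2$. This
equivalence and $\MA$ both remain true after adding $\lambda$ Cohen subsets of
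$\aleph_3$ to $W$.
\end{statement}

We use two published results. In both, $\lambda$ is a singular strong limit
cardinal of uncountable cofinality $\kappa$.

\begin{plainitem}{(4.1) Canonization}
(\cite{EHMR}, Lemma 28.1.) For every coloring of $[\lambda]^2$ with two colors
there is an increasing sequence $(H_\eta\mid\eta<\kappa)$ of uncountable subsets of
$\lambda$, whose cardinalities increase to $\lambda$, such that the color of a pair
from $\bigcup_\eta H_\eta$ depends only on the indices of the sets containing its
two points. Here ``increasing'' means that $H_\eta<H_\tau$ for $\eta<\tau$.
\end{plainitem}

\begin{plainitem}{(4.2) Lifting}
(\cite{SS}, Theorem 4*.) If $\kappa<\sigma=\sigma^{<\sigma}<\lambda$,
$\zeta<\kappa$ and $\kappa\to(\kappa,\zeta)^2$, then $\lambda\to(\lambda,\zeta)^2$
holds after adding $\lambda$ Cohen subsets of $\sigma$.
\end{plainitem}

\begin{proof}[Proof of Theorem 4]
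The model $W$ is obtained by a ccc forcing of power $\aleph_2$. So in $W$ we have
$2^\mu=\mu^+$ for all $\mu\ge\aleph_1$, and $\lambda$ is a strong limit. Let $W'$
be the extension of $W$ by $\lambda$ Cohen subsets of $\aleph_3$. It has the same
cardinals, cofinalities and subsets of $\omega_2$ as $W$. Hence in both models
$\MA+2^{\aleph_0}=\aleph_2$ holds, and the coloring $c$ of Theorem 1 witnesses
$\omega_1\not\to(\omega_1,\omega^2+1)^2$.

For the negative relation, in either model, divide $\lambda$ into consecutive
bounded intervals $I_\eta$, for $\eta<\omega_1$. Color the pairs inside each
$I_\eta$ red, and for $\eta<\tau$ give the pairs between $I_\eta$ and $I_\tau$ the
color $c(\eta,\tau)$. A red set meets only countably many intervals, so it has
power less than $\lambda$. A green set meets each interval at most once, so its
order type is at most $\omega^2$. Thus $\lambda\not\to(\lambda,\omega^2+1)^2$.

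For the positive relation in $W$, apply (4.1) to a given coloring. Each $H_\eta$ is
homogeneous, and we may assume that all of them are red. The colors between the
$H_\eta$ define a coloring of $[\omega_1]^2$, to which Theorem 3 applies. An
uncountable red set of indices yields a red set of power $\lambda$, and a green set
of indices of type $\omega^2$ yields a green set of the same type. So
$\lambda\to(\lambda,\omega^2)^2$ in $W$. Finally, this relation holds in $W'$ by
Theorem 3 and (4.2), applied in $W$ with $\kappa=\omega_1$, $\sigma=\aleph_3$ and
$\zeta=\omega^2$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AT} U. Abraham and S. Todor\v{c}evi\'c, \emph{Martin's axiom and
first-countable S- and L-spaces}, Handbook of Set-Theoretic Topology,
North-Holland, 1984, 327--346.

\bibitem{AS} U. Avraham and S. Shelah, \emph{Martin's axiom does not imply that
every two $\aleph_1$-dense sets of reals are isomorphic}, Israel J. Math.
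\textbf{38} (1981), 161--176.

\bibitem{EH} P. Erd\H{o}s and A. Hajnal, \emph{Unsolved problems in set theory},
Axiomatic Set Theory, Proc. Sympos. Pure Math. XIII, Part I, Amer. Math. Soc.,
1971, 17--48.

\bibitem{EHMR} P. Erd\H{o}s, A. Hajnal, A. M\'at\'e and R. Rado,
\emph{Combinatorial Set Theory: Partition Relations for Cardinals}, North-Holland,
1984.

\bibitem{Ha} A. Hajnal, \emph{Some results and problems on set theory}, Acta Math.
Acad. Sci. Hungar. \textbf{11} (1960), 277--298.

\bibitem{Ku} K. Kunen, \emph{Set Theory: An Introduction to Independence Proofs},
North-Holland, 1980.

\bibitem{La} R. Laver, \emph{Partition relations for uncountable cardinals
$\le2^{\aleph_0}$}, Infinite and Finite Sets (Keszthely, 1973), North-Holland,
1975, 1029--1042.

\bibitem{RT} D. Raghavan and S. Todor\v{c}evi\'c, \emph{Suslin trees, the bounding
number, and partition relations}, Israel J. Math. \textbf{225} (2018), 771--796.

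\bibitem{Sh} S. Shelah, \emph{The Erd\H{o}s--Rado arrow for singular cardinals},
Canad. Math. Bull. \textbf{52} (2009), 127--131; arXiv:math/0605385.

\bibitem{SS} S. Shelah and L. J. Stanley, \emph{Filters, Cohen sets and consistent
extensions of the Erd\H{o}s--Dushnik--Miller theorem}, J. Symbolic Logic
\textbf{65} (2000), 259--271; arXiv:math/9709228.

\bibitem{So} L. Soukup, \emph{Indestructible properties o
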